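\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand\PP{\mathbb P}
\newcommand\RR{\mathbb R}
\newcommand\eps{\epsilon}
\newcommand\g{\gamma}
\newcommand\de{\delta}
\newcommand\La{\Lambda}
\newcommand\Si{\Sigma}
\newcommand\Ga{\Gamma}
\newcommand\lra{\leftrightarrow}
\newcommand\rad{\mathrm{rad}}
\newcommand\vS{\mathsf S}
\newcommand\vN{\mathsf N}
\newcommand\vW{\mathsf W}
\newcommand\vE{\mathsf E}
\newcommand\sC{\mathcal C}
\newcommand\sG{\mathcal G}
\newcommand\wt{\widetilde}

\begin{document}

\title{Bond percolation on arbitrary isoradial graphs:\\ Uniform box-crossing and universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
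We prove that canonical bond percolation on every isoradial graph has the box-crossing property, with constants that do not depend on the graph. This removes both hypotheses, the bounded-angles property and the square-grid property, from a theorem of Grimmett and Manolescu. It follows that all these models are critical. We show also that their one-arm and alternating-arm probabilities agree with those of the square lattice, up to factors that depend only on the number of arms. The main tool is a bound, uniform in the angles, on the distance travelled by an open path when tracks are inserted into a rhombic tiling or deleted from it.
\end{abstract}

\section{Introduction}\label{sec:intro}

The large-scale behaviour of critical planar percolation is expected not to depend on the underlying graph. Isoradial graphs are a natural place to test this, because the embedding of such a graph prescribes edge-probabilities that ought to be critical, however irregular the graph may be.

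A plane graph $G$ is \emph{isoradial} if each face is inscribed in a unit circle whose centre is interior to that face. If an edge $e$ subtends the angle $\theta_e$ at the centres of its two faces, its \emph{canonical} probability $p_e$ is given by
\begin{equation}\label{eq:p}
\frac{p_e}{1-p_e}=\frac{\sin(\frac13[\pi-\theta_e])}{\sin(\frac13\theta_e)}.
\end{equation}
Grimmett and Manolescu \cite{GM} proved the box-crossing property, criticality, and the universality of arm exponents for this model under two hypotheses. The \emph{bounded-angles property} asks that the $\theta_e$ stay away from $0$ and $\pi$. The \emph{square-grid property} asks for two regularly spaced families of tracks, each of which is crossed in order by every track outside it. Their constants depend on the parameters in both hypotheses.

We show here that neither hypothesis is needed, and that the constants may be taken to be the same for all isoradial graphs.

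As far as we know, the theorem of \cite{GM} has remained the most general of its kind for percolation. Duminil-Copin, Li, and Manolescu \cite{DLM} extended it to the random-cluster model on doubly periodic graphs. They also obtained uniform estimates along a particular family of degenerating square lattices, and thereby treated the quantum model. Asymptotic rotational invariance was proved in \cite{DKKMO}, and Hansen and Manolescu \cite{HM} have shown that all doubly periodic isoradial graphs have the large-scale geometry of the square lattice. They name unbounded angles and the absence of a square grid as the two obstacles to general graphs, and remark that new ideas are needed. For the square lattice itself, conformal invariance has been announced in \cite{OAI}. We use none of these later theorems.

We overcome the two obstacles for crossing estimates and arm probabilities. We do not prove that the scaling limit is the same on all isoradial graphs, as is conjectured in \cite{HM}. Our proof uses compactness, and gives no numerical values for the constants.

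As in \cite{GM}, the basic tool is the star--triangle transformation, whose action on rhombic tilings is described by Kenyon \cite{Ken}. In \cite{GM} it is used to exchange parallel tracks of a square lattice, and the motion of an open path is bounded by a growth process. We sweep a track across an \emph{arbitrary} tiling, and measure the motion by Euclidean length and area instead of by counting edges. The resulting bound does not involve the angles. It allows us to delete a small multiple of $n$ tracks without disturbing crossings on the scale $n$. When the angles degenerate, a box of size $n$ may meet far more than $n$ tracks. An area count shows that most of these are then nearly straight and locally nearly parallel, and we cross them by a separate argument.

The paper is organized as follows. Definitions are in Section \ref{sec:def} and the results in Section \ref{sec:main}. Section \ref{sec:til} concerns operations on tilings, and Section \ref{sec:stt} their effect on open paths. The box-crossing property is proved in Section \ref{sec:kappa} for tilings that omit an interval of directions, and in Section \ref{sec:gen} in general. Arm probabilities are the subject of Section \ref{sec:arms}.

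We write $D(x,r)$ for the closed disc with centre $x$ and radius $r$, and $U^r$ for the closed $r$-neighbourhood of a set $U$. The positive constants $c$, $C$ may change from line to line.

\section{Isoradiality and the box-crossing property}\label{sec:def}

\subsection{Isoradial graphs}

Our only standing conventions are that the faces of $G$ cover the plane, and that a bounded set meets finitely many of them. Joining the centre of each face to the vertices of that face gives an edge-to-edge tiling $G^\Diamond$ by rhombi of unit side. We colour the vertices of $G$ \emph{black} and the centres \emph{white}. Each rhombus has a black diagonal, which is an edge of $G$, and a white diagonal, which is an edge of the dual graph $G^*$. The dual is isoradial also, so the two colours play symmetric roles.

For a diagonal $e$, let $e^*$ be the other diagonal of its rhombus, and $a_e$ the area of that rhombus. Then
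\[
|e|=2\sin(\tfrac12\theta_e),\qquad |e|^2+|e^*|^2=4,\qquad a_e=\tfrac12|e|\,|e^*|.
\]
By \eqref{eq:p}, $p_{e^*}=1-p_e=\sin(\frac13\theta_e)/\cos(\frac16\pi-\frac13\theta_e)$. Since $\frac23\sin(\frac12\theta)\le\sin(\frac13\theta)\le\sin(\frac12\theta)$ on $[0,\pi]$,
\begin{equation}\label{eq:len}
\tfrac13|e|\le 1-p_e\le |e|,\qquad\text{whence}\qquad p_e\le \exp(-\tfrac13|e|),\quad p_e\le|e^*|.
\end{equation}

\subsection{Percolation on isoradial graphs}

Let $T$ be a rhombic tiling of a simply connected region, with its vertices properly coloured black and white. Under $\PP_T$, exactly one diagonal of each rhombus is \emph{open}. The choices are independent, and $e$ is chosen with probability $p_e$. We write $\PP_G$ when $T=G^\Diamond$. An \emph{open path} is a path of open diagonals. It has a single colour, and open paths of different colours are disjoint. The open cluster of $v$ is $C_v$, and $\rad(C_v)=\sup\{|w-v|:w\in C_v\}$.

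We extend the colouring to the plane as follows. In each rhombus, cut off the two corners not on the open diagonal by segments joining midpoints of sides. Each corner takes the colour of its vertex, and the remaining \emph{core} takes the colour of the open diagonal. The cutting segments form disjoint simple curves, called \emph{interfaces}. A monochromatic curve is followed within distance $\frac12$ by an arc (possibly a point) of an open path.

The following lemma replaces the usual finite-energy property.

\begin{lemma}\label{lem:fe}
There is an absolute constant $C$ such that, for any disc $D$ of radius $r\ge1$, with probability at least $e^{-Cr^2}$ the open white diagonals meeting $D$ contain no cycle and no self-avoiding path of Euclidean length $5$ or more.
\end{lemma}

\begin{proof}
Consider the white diagonals meeting $D$. Their rhombi have total area at most $Cr^2$. If $|e|\ge1$, then $p_e\le\min\{\frac23,2a_e\}$ by \eqref{eq:len}, so that $1-p_e\ge\exp(-4a_e)$. All such diagonals are therefore closed with probability at least $e^{-Cr^2}$.

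If $|e|<1$, then $|e|\le 2a_e$, and the rhombus has angle exceeding $\frac23\pi$ at the endpoints of $e$. These diagonals thus form disjoint paths and cycles, with total length at most $Cr^2$. Cut each into consecutive blocks with lengths in $[1,2)$, and a remainder shorter than $1$. A cycle surrounds a face of $G^*$, so it is longer than $1$ and contains a block. By \eqref{eq:len}, a block contains a closed diagonal with probability at least $1-e^{-1/3}$. It suffices that this happen in each of the at most $Cr^2$ blocks.
\end{proof}

\subsection{The box-crossing property}

A rectangle is \emph{crossed} in a given colour if it contains an arc of an open path of that colour joining its two shorter sides (or a specified pair of opposite sides, for a square). A model has the \emph{box-crossing property} if, for each aspect-ratio, the crossing probabilities of large rectangles are bounded below, uniformly in size, position, and orientation. By the Harris inequality, one may then construct circuits in annuli and paths along macroscopic corridors; see \cite{Gri} for such standard arguments.

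We shall use the following special case of the theorem of \cite{GM}.

\begin{thm}[{\cite[Cor.\ 6.2]{GM}}]\label{thm:GM}
For $\kappa>0$, the isoradial embeddings of the square lattice with all $\theta_e\in[\kappa,\pi-\kappa]$ have the box-crossing property, with constants depending only on $\kappa$.
\end{thm}

If the box-crossing property fails for black paths, then some deterministic set is followed by a white path with probability tending to $1$. In the next lemma and its applications, $n$ tends to infinity along some sequence.

\begin{lemma}\label{lem:cont}
Let $\rho\ge1$. Suppose that $T_n$ is a tiling in which some $\rho n\times n$ rectangle centred at the origin has a black crossing with probability tending to $0$. There exist a compact connected set $\Ga$ of diameter at least $\frac12$, and a subsequence, along which
\begin{equation}\label{eq:cont}
\PP_{T_n}\bigl(\text{some white open path is within Hausdorff distance $\de n$ of $n\Ga$}\bigr)\to1
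\end{equation}
for every $\de>0$.
\end{lemma}

\begin{proof}
By duality, with probability tending to $1$ there is a white open path in $D(0,2\rho n)$ with diameter at least $\frac12n$. The compact connected subsets of $D(0,2\rho)$ with diameter at least $\frac12$ form a compact space in the Hausdorff metric. Cover this space by finitely many balls of radius $1/k$. For each ball, the event that it contains a rescaled white open path is monotone. By the Harris inequality (the `square-root trick'), one of these events has probability tending to $1$ along a subsequence. Take a diagonal subsequence in $k$, and let $\Ga$ be a limit point of the centres of the chosen balls.
\end{proof}

\section{Main results}\label{sec:main}

\begin{thm}\label{thm:main}
For $\rho\ge1$, there exists $\de(\rho)>0$ such that, for every isoradial graph $G$ and every rectangle $Q$ with side-lengths $n\ge10$ and $\rho n$,
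\[
\PP_G(Q\text{ has a black crossing})\ge\de(\rho).
\]
\end{thm}

Since the $p_e$ may approach $0$ and $1$, the appropriate perturbation of the model is multiplicative. For $\beta>0$, let $\PP_{G,\beta}$ be the product measure obtained by multiplying the odds $p_e/(1-p_e)$ of each edge of $G$ by $\beta$. Let $\|C_v\|$ be the number of squares of the unit grid that contain a vertex of $C_v$.

\begin{thm}[Criticality]\label{thm:crit}
The following hold for all isoradial graphs $G$, all vertices $v$ of $G$, and all $k\ge1$.
\begin{enumerate}
\item[\rm(a)] There are absolute constants $a,b,c,d>0$ with $ak^{-b}\le\PP_G(\rad(C_v)\ge k)\le ck^{-d}$. In particular, $\PP_G$-a.s.\ all open clusters are finite.
\item[\rm(b)] For $\beta<1$, there are $f,g>0$ depending only on $\beta$ with $\PP_{G,\beta}(\|C_v\|\ge k)\le fe^{-gk}$.
\item[\rm(c)] For $\beta>1$, there is $h>0$ depending only on $\beta$ with $\PP_{G,\beta}(v\lra\infty)\ge h$. Moreover, $G$ has $\PP_{G,\beta}$-a.s.\ a unique infinite open cluster.
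\end{enumerate}
\end{thm}

The perturbation changes each $p_e$ by at most $\frac14|\log\beta|$, and $\|C_v\|$ is comparable to $|C_v|$ when the angles are bounded. Theorem \ref{thm:crit} therefore contains \cite[Thm 3.2]{GM}.

Let $A_1(x;r,R)$ be the event that a black curve crosses the annulus $\{z:r\le|z-x|\le R\}$. For even $k$, let $A_k(x;r,R)$ be the event that it is crossed by $k$ disjoint monochromatic curves with alternating colours. Let $\PP_\square$ be the measure of the tiling by unit squares, that is, bond percolation on the square lattice with $p=\frac12$.

\begin{thm}[Universality]\label{thm:arms}
Let $k\in\{1,2,4,6,\dots\}$. There exist $C$ and $r_0$, depending only on $k$, such that the following hold for every isoradial graph $G$.
\begin{enumerate}
\item[\rm(a)] For $x\in\RR^2$ and $r_0\le r<R$,
\[
C^{-1}\PP_\square[A_k(0;r,R)]\le\PP_G[A_k(x;r,R)]\le C\,\PP_\square[A_k(0;r,R)].
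\]
\item[\rm(b)] Let $k=1$ and $\pi_1(R)=\PP_\square[A_1(0;r_0,R)]$. For vertices $v,w$ of $G$ at distance $R\ge4r_0$,
\[
C^{-1}\pi_1(R)^2\le\PP_G(v\lra w)\le C\pi_1(R)^2.
\]
\end{enumerate}
\end{thm}

Thus, if the one-arm exponent, an alternating-arm exponent, or the connectivity exponent exists for one isoradial graph, it exists for all and takes the same value.

We end this section by deducing criticality from Theorem \ref{thm:main}. The use of a decision tree in part (b) follows \cite{DRT}.

\begin{proof}[Proof of Theorem \ref{thm:crit}]
(a) The upper bound comes from white circuits in disjoint annuli. By Lemma \ref{lem:fe}, $v$ is joined to distance $100$ with probability bounded below. The lower bound follows on adding a bounded number of black crossings on each dyadic scale.

(b) Let $E=A_1(x;n,3n)$ and $\beta\le1$. By Theorem \ref{thm:main}, $\PP_{G,\beta}(E)\le1-c$ for large $n$. To decide whether $E$ occurs, choose $s$ uniformly in $[n,3n]$ and explore the black clusters that meet $\partial D(x,s)$. White circuits show that a rhombus at distance $t\ge1$ from this circle is examined with probability at most $Ct^{-c}$. Each rhombus is thus examined with probability at most $Cn^{-c}$. By the OSSS inequality for product measures \cite{OSSS} and Russo's formula,
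\[
\PP_{G,\beta}(E)\bigl(1-\PP_{G,\beta}(E)\bigr)\le Cn^{-c}\sum_{e\in G}\mathrm{Cov}(1_E,1_{\{e\text{ open}\}})
=Cn^{-c}\,\frac{d\,\PP_{G,\beta}(E)}{d\log\beta}.
\]
On integrating, we find that $\PP_{G,\beta}(E)\to0$ as $n\to\infty$ for fixed $\beta<1$, uniformly in $G$ and $x$. Call a square of the grid of mesh $n$ \emph{bad} if $E$ occurs with $x$ at its centre. These events have bounded range of dependence, and a large cluster meets only bad squares. For $n$ large and fixed, a Peierls argument gives an exponential tail for the connected set of bad squares containing a given square. This implies (b).

(c) The white diagonals have law $\PP_{G^*,1/\beta}$. By the last argument, there exists $r=r(\beta)$ such that, with probability at least $\frac12$, no white circuit around $v$ leaves $D(v,r)$. By Lemma \ref{lem:fe}, with probability at least $e^{-Cr^2}$ there is no white circuit in $D(v,r)$. The Harris inequality gives the first claim. An infinite cluster exists a.s.\ by the zero--one law. It is unique because there are a.s.\ black circuits around every disc.
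\end{proof}

\section{Isoradial graphs and rhombic tilings}\label{sec:til}

\subsection{Patches and tracks}

A \emph{patch} is a tiling of a convex polygon by finitely many unit rhombi. From now on, an \emph{edge} is a side of a rhombus. De Tili\`ere \cite[Sect.\ 4.1]{dT} showed that any finite simply connected part of a rhombic tiling of the plane may be completed to a patch. (Her standing assumption that only finitely many angles occur plays no role in this finite construction; see also \cite[Sect.\ 2.5]{HM}.) Our events are local and our measures are product measures, so we may replace $G^\Diamond$ by a patch that agrees with it on a disc as large as we wish.

A \emph{track} is a maximal sequence of rhombi, each of which is entered and left through opposite sides. These sides are translates of one unit vector, the \emph{transverse vector}. Its direction modulo $\pi$ is called the \emph{direction} of the track. Each rhombus lies in two tracks, and its area is the sine of the angle between their directions. The tracks of a patch begin and end on its boundary.

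The width of a rhombus, measured perpendicularly to a side, equals its area. Therefore:
\begin{equation}\label{eq:strip}
\parbox{0.82\textwidth}{a run of consecutive rhombi of a track, with total area $a$, lies in a strip of width $a$ parallel to the transverse vector.}
\end{equation}

\subsection{Insertion and deletion of tracks}\label{sec:ins}

Fix a unit vector $u$, and think of it as pointing upwards. A \emph{section} (or \emph{$u$-section}) of a patch is a path of edges, each pointing strictly to the right, that joins a leftmost point of the patch to a rightmost point. We identify a section with the function whose graph it is. By convexity, every vertex that is not rightmost has an edge pointing strictly to the right, and similarly to the left. Hence every strictly rightward path extends to a section.

To \emph{insert} a track along a section $\g$, translate the part of the patch above $\g$ by $u$, and fill the gap with the rhombi of $\g+[0,1]u$. The result is a patch. The inverse operation is \emph{deletion}. Any track may be deleted, and either side of it may be chosen to stay fixed. Each operation moves points by at most $1$. We record two simple consequences.
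\begin{itemize}
\item A track that does not meet a given disc may be deleted without changing the tiling in that disc.
\item By inserting tracks with two given directions along its boundary, a patch may be enlarged to cover any bounded set, or extended to a tiling of the plane.
\end{itemize}

A rhombus with no vertical side has a leftmost vertex $\vW$, a rightmost vertex $\vE$, and vertices $\vS$ below and $\vN$ above the diagonal $\vW\vE$. We call $\vS\vN$ its \emph{spine}. The rhombus contains the upward direction at $\vS$ and the downward direction at $\vN$. Each vertex is therefore the lower end of at most one spine, and the upper end of at most one. The spines thus form disjoint ascending paths, which we call \emph{chains}.

A \emph{layer} is the closed region $\Si$ between two sections $\g\le\g'$, provided it contains no vertical edge. Each vertex of $\Si$ not on $\g'$ is the vertex $\vS$ of a rhombus of $\Si$.

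\begin{lemma}\label{lem:order}
In a layer, one may pass from $\g$ to $\g'$ through a sequence of sections, each obtained from the last by replacing the path $\vW\vS\vE$ of one rhombus by $\vW\vN\vE$.
\end{lemma}

\begin{proof}
Take a maximal open interval on which $\g<\g'$. Each edge of $\g$ over this interval is the side $\vW\vS$ or the side $\vS\vE$ of the rhombus above it. The first edge is of the first type, and the last is of the second. Hence some edge of the first type is followed by one of the second. Their rhombi have the same vertex $\vS$, and so coincide. Move $\g$ over this rhombus and iterate.
\end{proof}

\section{The star--triangle transformation}\label{sec:stt}

\subsection{Flips and sweeps}

Three rhombi around a vertex of degree $3$ form a hexagon. Their diagonals form a star of one colour and a triangle of the other. The hexagon has one other rhombic tiling, in which the roles of the colours are exchanged. The star--triangle relation states that the open connections inside the hexagon between its six boundary vertices have the same law for the two tilings \cite[Sects 5.1, 5.2]{GM}.

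A \emph{flip} changes the tiling of the hexagon, and samples the three new states from their canonical law conditioned on these connections, using fresh randomness. A flip preserves the canonical measure, and all connections between surviving vertices. The time-reversal of a flip is a flip.

Let $\Si$ be a layer between $\g$ and $\g'$, and suppose a track has been inserted along $\g$. A \emph{sweep} moves this track to $\g'$ through the sections of Lemma \ref{lem:order}. Write $v^+=v+u$. Passing over a rhombus of $\Si$ is a flip of the hexagon $\vW\,\vS\,\vE\,\vE^+\vN^+\vW^+$, whose diagonals are as follows.
\begin{center}
\begin{tabular}{lll}
&star&triangle\\ \hline
before the flip\quad{}&centre $\vS^+$, tips $\vW,\vE,\vN^+$\quad{}&$\vS,\vW^+,\vE^+$\\
after the flip&centre $\vN$, tips $\vS,\vW^+,\vE^+$&$\vW,\vE,\vN^+$
\end{tabular}
\end{center}
The flip destroys $\vS^+$ and creates $\vN$. The time-reversal of a sweep is a sweep with $-u$ in place of $u$.

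\subsection{The displacement of open paths}

Consider a deterministic sequence of sweeps applied to a finite tiling with its canonical measure. The vector $u$ may vary from sweep to sweep. Between sweeps, rhombi may be discarded at the boundary, or attached there with independent canonical states. A vertex is called \emph{fixed} if it is never destroyed.

\begin{prop}\label{prop:speed}
There are absolute constants $\La\ge2$ and $C$ with the following property. Suppose there are at most $m$ sweeps, where $m\ge1$, and let $D$ be a disc of radius $\rho\ge1$. With probability at least $1-C\rho^2e^{-m}$, the following holds for every initial open path $\pi\subseteq D$ such that:
\begin{enumerate}
\item[\rm(i)] $\pi^{\La m}$ meets no discarded rhombus, and
\item[\rm(ii)] the endpoints of $\pi$ are more than $2\La m$ apart, or are both fixed.
\end{enumerate}
At every later time, $\pi^{\La m}$ contains an open path of the same colour whose endpoints are within $\La m$ of those of $\pi$. Fixed endpoints do not move.
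\end{prop}

\begin{proof}
\emph{Marks.} Consider the flip at a rhombus with spine $e$. Call it \emph{forward-marked} if, after the flip, $\vS\vN$ is the only open diagonal of the new star. Given the past, this is impossible unless the tips of the new star are pairwise unconnected in the hexagon. In that case the star is sampled conditionally on having at most one open diagonal, and so $\vS\vN$ is open with probability at most $p_e$. Hence any given set of flips is entirely forward-marked with probability at most the product of the corresponding $p_e$.

Call the flip \emph{backward-marked} if, before the flip, $\vS^+\vN^+$ is the only open diagonal of the old star. The same bound holds for backward marks, by time-reversal.

\emph{Transport.} We update the path at each flip, allowing repeated vertices. Each new vertex is given a \emph{parent} on the old path.

Suppose first that the path has the colour of $\vN$. Replace each of its steps $XY$ in the old triangle by $X\vN Y$, which is open. The only new vertex is $\vN$. Each side of the triangle contains $\vW^+$ or $\vE^+$, so we may take one of these as parent.

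Suppose next that the path visits $\vS^+$. If it ends there, we first prolong it by an open diagonal to $\vW$ or $\vE$, if there is one. If there is none, the flip is backward-marked, and we prolong the path to $\vN^+$. Now replace each passage $X\vS^+Y$ by a shortest open path from $X$ to $Y$ in the new triangle. New vertices have parent $\vS^+$. The vertex $\vN^+$ is new only if it is needed to join $\vW$ to $\vE$. In that case $\vW\vN^+$ and $\vE\vN^+$ are open and $\vW\vE$ is closed, so the flip is forward-marked.

Within one sweep, all parents are of the form $v^+$. A line of descent therefore passes through vertices $v_0^+,\dots,v_j^+$, where $v_0,\dots,v_j$ is a forward-marked part of a chain, and then makes at most one more step, to a neighbour of $v_j$. An endpoint moves in the same way along a backward-marked part of a chain.

Define a \emph{trail} to be a sequence $\sigma_1,\dots,\sigma_m$, in which $\sigma_i$ is either a point of the plane or a sub-path of a chain of the $i$th sweep. We require that $\sigma_1$ start within distance $3$ of $D$, and $\sigma_{i+1}$ within distance $3$ of the end of $\sigma_i$. It suffices to show that, with the stated probability, every forward-marked trail and every backward-marked trail has total length at most $Cm$. By (i), the path then never reaches a discarded rhombus. By (ii), it never collapses to a single vertex that is about to be destroyed.

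\emph{Counting trails.} The number of chains near a point is unbounded, so we count them with weights. Cut each chain into consecutive \emph{blocks} with lengths in $[1,3)$, and a remainder shorter than $1$. For a block $b$, let $p(b)=\prod_{e\in b}p_e$ and $a(b)=\sum_{e\in b}a_e$. We claim that
\begin{equation}\label{eq:block}
p(b)\le e^{-1/3},\qquad p(b)\le\sqrt2\,a(b).
\end{equation}
The first inequality follows from \eqref{eq:len}. If some $e\in b$ has $|e|\ge\sqrt2$, then $p(b)\le|e^*|\le\sqrt2\,a_e$. Otherwise $|e^*|\ge\sqrt2$ for all $e\in b$, and $a(b)\ge1/\sqrt2$. This proves \eqref{eq:block}.

Let $\ell_i$ be the number of whole blocks in $\sigma_i$, so that $\sigma_i$ has length at most $3\ell_i+6$. Let $Q_i$ be the unit grid square in which $\sigma_i$ starts. The first whole block starts within distance $3$ of $Q_i$, and determines the others. Distinct blocks of a sweep use distinct rhombi, so the possible first blocks have total area at most $C$. Given $Q_i$ and $\ell_i$, the sum of $\prod p(b)$ over the possible strings of blocks is thus at most $Ce^{-\ell_i/3}$, by \eqref{eq:block}. There are then at most $C(1+\ell_i)^2$ choices for $Q_{i+1}$. The probability that some marked trail has $\sum_i\ell_i\ge L$ is therefore at most
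\[
C\rho^2e^{-L/6}\Bigl(\sum_{\ell\ge0}C(1+\ell)^2e^{-\ell/6}\Bigr)^m.
\]
Take $L$ to be a sufficiently large absolute multiple of $m$.
\end{proof}

\begin{cor}\label{cor:stab}
Let the patch $T'$ be obtained from the patch $T$ by at most $m$ insertions and deletions, where $m\ge1$. Let $U$ lie in a disc of radius $\rho\ge1$, and suppose $T$ covers $U^{2\La m}$. If $X,Y\subseteq U$ are more than $2\La m$ apart, then, for each colour,
\[
\PP_{T'}\bigl(X^{\La m}\lra Y^{\La m}\text{ in }U^{\La m}\bigr)\ge\PP_T(X\lra Y\text{ in }U)-C\rho^2e^{-m}.
\]
\end{cor}

Here, each operation preserves the colours on the side that stays fixed. Our lower bounds will always hold for both colours, so we need not keep track of this.

\begin{proof}
To delete a track, sweep it to the boundary and discard it. To insert one, reverse this procedure. The boundary moves by at most $m$ in all, so Proposition \ref{prop:speed} applies.

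This assumes that no other track has the direction of the one being swept. If one does, first turn the transverse vector of the swept track through a small angle, and extend its section along the boundary as necessary. Apart from thin rhombi added at the boundary, positions and probabilities change by amounts that vanish with the angle. The tilings are finite, so the inequality follows in the limit.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: Tilings with a missing direction}\label{sec:kappa}

\subsection{Outline of proof}

Fix $\kappa\in(0,\frac14\pi)$ and $u=(0,1)$. A \emph{$\kappa$-patch} is a patch whose edges all make an angle at least $\kappa$ with the vertical. Its rhombi may be arbitrarily thin. Let $K=1/\sin\kappa$. Each edge has horizontal extent at least $1/K$, and each section is $K$-Lipschitz. Constants in this section may depend on $\kappa$.

\begin{prop}\label{prop:kappa}
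For $\rho\ge1$, there exist $c,n_0>0$ depending only on $\rho$ and $\kappa$ such that any $\rho n\times n$ rectangle with $n\ge n_0$ that is covered by a $\kappa$-patch is crossed, in each colour, with probability at least $c$.
\end{prop}

Let $\Si$ be a layer of a $\kappa$-patch, between sections $\g\le\g'$. Its \emph{thickness} is the function $\g'-\g$. Keeping $\Si$ fixed, insert tracks with transverse vector $\pm u$, called \emph{rows}, below $\g$ and above $\g'$. We call the result the \emph{sandwich} of $\Si$. The number of rows is immaterial, so long as $\Si$ and the rows cover the region of interest. The rows on each side form part of a square lattice to which Theorem \ref{thm:GM} applies.

For a given colour, let $X(z,h,r)$ be the event that $D(z,r)$ contains an open path of the sandwich from a vertex at least $h$ below $\g$ to a vertex at least $h$ above $\g'$. These distances are measured vertically. We bound the probability of this event from below, first when the edges of $\Si$ are nearly parallel, and then for any thin layer. On deleting the rows, we obtain enough black paths to contradict \eqref{eq:cont}.

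\subsection{Layers with nearly parallel edges}

The next proof follows the highest point of a cluster through a sequence of flips. This idea appears in \cite[Sect.\ 6.3]{GM}, and in a different form in \cite{DKKMO}.

\begin{lemma}\label{lem:flat}
There exist $\sigma,c,\lambda>0$ such that the following holds for large integers $m$. Let $z\in\g$, and let $\Si$ extend horizontally at least $\lambda m$ on each side of $z$. Suppose that the thickness at $z$ is at most $\sigma m$, and that the directions of any two edges of $\Si$ differ by at most $\sigma$. Then $X(z,m,\lambda m)$ has probability at least $c$.
\end{lemma}

\begin{proof}
We treat the colour black. Let $\lambda_1\ge3$ be an integer, and $M=\lambda_1m$. We work in the region $\Si+[0,M]u$, tiled initially by $M$ rows above $\g$ followed by the translate $\Si+Mu$. Sweep the rows through the layer one at a time. Each sweep lowers the layer from $\Si+(k+1)u$ to $\Si+ku$ for some $k$, and we stop at $\Si+mu$.

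Let $I$ be the set of black vertices of $\g$ within horizontal distance $m$ of $z$. At any time, let $\sC$ be the set of vertices joined to $I$. By Theorem \ref{thm:GM}, $\sC$ initially meets $\g+3mu$ with probability at least some $c_1>0$ not depending on $\lambda_1$. By the same theorem, we may fix $\lambda_1$ so that, with probability at least $1-\frac14c_1$, the initial rows contain a white path in $D(z,M/(2K))$ that joins vertices of $\g$ on opposite sides of $I$. Its endpoints are fixed. Let $\lambda_2=(1+\La)\lambda_1$, and call $\sC$ \emph{confined} if $\sC\subseteq D(z,\lambda_2m)$. By Proposition \ref{prop:speed} applied to the white path, the event
\[
F=\{\sC\text{ initially meets }\g+3mu,\text{ and is confined at all times}\}
\]
has probability at least $\frac12c_1$ for large $m$.

Consider the $m$ sweeps with $k=3m-1,\dots,2m$. During such a sweep, say that $\sC$ has \emph{escaped} if it contains a vertex $v+ju$ with $v\in\g'$ and $j\ge k$. Such a vertex is never destroyed later. If $F$ occurs and $\sC$ escapes, the final configuration has a black path in $D(z,\lambda_2m)$ from $m$ below the layer to at least $m$ above it. With $\lambda=\lambda_2+1$, it is thus enough to prove that
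\begin{equation}\label{eq:goal}
\PP(F,\ \sC\text{ does not escape in these $m$ sweeps})\le C\sigma,
\end{equation}
where $C$ does not depend on $\sigma$.

\emph{A height function.} Take $\sigma\le\kappa/4$, and let $\nu$ be the upward unit normal to some edge of $\Si$. Every edge $d$ of $\Si$ has $|\nu\cdot d|\le\sigma$. Every spine $e=\vS\vN$ has $|e|\le\sigma$ and, being perpendicular to $\vW\vE$, has $\nu\cdot(\vN-\vS)\ge\frac12|e|$. During a sweep, call a vertex \emph{current} if it is of the form $v+ju$ with $v$ a vertex of $\Si$ and $j\in\{k,k+1\}$. Give it the height
\[
H(v+ju)=\nu\cdot v-\sigma j.
\]
Let $h$ be the greatest height of a current vertex of $\sC$, with $h=-\infty$ if there is none. On $F$, $h$ is finite at the start of the $m$ sweeps.

Until $\sC$ escapes, $h$ does not decrease. Indeed, if the destroyed vertex $\vS^+$ is in $\sC$, then so is one of $\vW$, $\vE$, $\vN^+$, and none of these has smaller height. Furthermore, the vertices that cease to be current between two sweeps lie on $\g'+(k+1)u$, and so are not in $\sC$.

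For a flip $f$ with spine $e_f$, let $E_f$ be the event that, just before $f$, the set $\sC$ is confined, has not escaped, and contains $\vS$, and that $H(\vS)=h$. This event depends only on the set $\sC$. Let $J_f$ be the event that $\vN\in\sC$ just after $f$. We prove three inequalities.

First,
\begin{equation}\label{eq:one}
\sum_f|e_f|\,1_{E_f\cap J_f}\le C\sigma m.
\end{equation}
On $E_f\cap J_f$, the value of $h$ rises from $H(\vS)$ to $H(\vN)\ge H(\vS)+\frac12|e_f|$. By the hypotheses on the thickness and the directions, the heights of all current vertices in $D(z,\lambda_2m+2)$ during the $m$ sweeps lie in one interval of length $C\sigma m$. The monotonicity of $h$ gives \eqref{eq:one}.

Secondly, on the event in \eqref{eq:goal},
\begin{equation}\label{eq:two}
\sum_f1_{E_f\setminus J_f}\ge m.
\end{equation}
At the end of a sweep, take a current vertex of $\sC$ with height $h$. Since $\sC$ has not escaped, it is $v+ku$ with $v\notin\g'$. It was therefore the vertex $\vS$ of some flip $f$ of this sweep. At that time it was in $\sC$, because flips preserve connections, and its height was maximal, because $h$ is monotone. Thus $E_f$ occurred. The event $J_f$ did not, since $H(\vN)>H(\vS)$. This gives \eqref{eq:two}.

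Thirdly,
\begin{equation}\label{eq:three}
\PP(E_f\setminus J_f)\le C|e_f|\,\PP(E_f\cap J_f).
\end{equation}
Condition on the states outside the hexagon at the time of $f$. The states inside, both before and after $f$, then have their canonical laws. On $E_f\setminus J_f$, the diagonal $\vS\vN$ is closed after $f$, which has probability at most $|e_f|$ by \eqref{eq:len}. Suppose that $E_f\setminus J_f$ is possible, given the outside. When it occurs, no open side of the old triangle meets $\sC$, since both ends of such a side are joined to $\vN$ by the flip. Closing all three sides therefore leaves $\sC$ unchanged, so $E_f$ occurs whenever they are all closed. It follows that $E_f\cap J_f$ occurs whenever $\vS\vN$ is the only open diagonal of the new star. The diagonals $\vN\vW^+$ and $\vN\vE^+$ have length at least $2\sin(\frac12\kappa)$, and $|e_f|\le\sigma$. By \eqref{eq:len}, this state of the star has probability at least $c$, and \eqref{eq:three} follows.

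Sum \eqref{eq:three} over $f$, and use \eqref{eq:one} and \eqref{eq:two}, to obtain \eqref{eq:goal}. Finally, choose $\sigma$ small.
\end{proof}

\subsection{Thin layers}

\begin{lemma}\label{lem:thin}
There exist $\eps,c>0$ such that the following holds for large $n$. Let $z\in\g$. Suppose that $\Si$ extends horizontally at least $n$ on each side of $z$, and has thickness at most $\eps n$ over that range. Then $X(z,\eps n,n)$ has probability at least $c$.
\end{lemma}

\begin{proof}
Take $z=0$, and let $\eta=1/(100K\La)$ and $\de=\eta/(8K)$. The small constant $\eps$ is chosen last. Let $N$ be the number of tracks having a rhombus in $\Si$ that meets the vertical axis.

\emph{Case 1: $N\le\eta n$.} Delete these $N$ tracks from the sandwich. The rhombi of $\Si$ on the axis collapse to a point, so the two sections now share a vertex $o$ with $|o|\le\eta n+1$. The vertical segment through $o$ across the rows is now a path of edges. Extend it to a $(1,0)$-section, and insert $\lceil\eta n\rceil$ tracks along this section. The new patch contains the rectangle $o+[0,\eta n]\times[-\frac12n,\frac12n]$, tiled by unit squares. This rectangle is crossed vertically with probability at least $c$.

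Undo the insertions and deletions, and apply Corollary \ref{cor:stab} with $m=\lceil3\eta n\rceil$. With probability at least $c-o(1)$, the sandwich has an open path in $D(0,n)$ with endpoints within $2\La m$ of $\pm\frac12nu$. Since $4K\La m\le n/6$, this path realises $X(0,\eps n,n)$.

\emph{Case 2: $N>\eta n$.} A track other than a row enters each rhombus of $\Si$ through a lower side and leaves through an upper side. Its part in $\Si$ is therefore a single run from $\g$ to $\g'$. At most $\frac13\eta n$ edges of $\g$ lie over $[-\de n,\de n]$. The runs of at least $\frac23\eta n$ of the $N$ tracks must therefore leave this range. After a reflection, we may suppose that at least $\frac13\eta n$ tracks run within $\Si$ from one side of the slab $V=[0,\de n]\times\RR$ to the other. We say that these tracks \emph{span} $V$.

Call a track \emph{lean} if its rhombi in $\Si$ that meet $V$ have total area at most $\sqrt\eps\,n$. All the rhombi of $\Si$ meeting $V$ have total area at most $\eps n^2$, so at most $2\sqrt\eps\,n$ tracks are not lean. For small $\eps$, at least $\frac14\eta n$ lean tracks span $V$. Let $w$ be the direction of one of them. By \eqref{eq:strip}, $\Si\cap V$ lies within $2\sqrt\eps\,n$ of a line with direction $w$.

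We claim that every lean track that passes through $\Si$ in the middle third of $V$ has direction within $C\sqrt\eps$ of $w$. Suppose first that it runs within $\Si$ across one of the outer thirds. The ends of this run are at least $\frac13\de n$ apart and are close to the above line, so the claim follows from \eqref{eq:strip}. This applies in particular to the lean spanning tracks. Otherwise, the track goes from $\g$ to $\g'$ inside $V$, and so crosses all the lean spanning tracks there. If its direction makes an angle $\phi\le\frac12\pi$ with $w$, the areas of these crossings give
\[
\tfrac14\eta n\,(\sin\phi-C\sqrt\eps)\le\sqrt\eps\,n,
\]
and the claim follows again.

Let $\sigma$, $\lambda$ be as in Lemma \ref{lem:flat}. Let $z_1$ be the point of $\g$ on the centre line of $V$, and $D_1=D(z_1,\de n/7)$. Call a track \emph{exceptional} if it is not a row and its direction differs from $w$ by more than $\frac12\sigma$. Within the rows, the other tracks run vertically. Hence, by the claim, no exceptional track meeting $D_1$ is lean when $\eps$ is small.

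Delete the exceptional tracks that do not meet $D_1$, leaving $D_1$ unchanged. Then delete the remaining ones, which number at most $m'=\lceil2\sqrt\eps\,n\rceil$. The result covers $D(z_1,\de n/7-m')$, and is the sandwich of a layer whose edge-directions differ by at most $\sigma$. Its lower section has a point $z_2$ within $m'$ of $z_1$, at which the thickness is at most $\eps n+4Km'$.

Let $m=\lfloor\de n/(14\lambda)\rfloor$. The ratio $m'/m$ is as small as we wish when $\eps$ is small. Lemma \ref{lem:flat} then shows that $X(z_2,m,\lambda m)$ has probability at least $c$ in the new sandwich. Re-insert the tracks that met $D_1$, and apply Corollary \ref{cor:stab} with $m'$ operations. The path and the sections move by at most $\La m'$. With probability at least $c-o(1)$, we obtain an open path in $D_1$ from $\frac12m$ below $\g$ to $\frac12m$ above $\g'$. This path realises $X(0,\eps n,n)$.
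\end{proof}

We now remove the rows. In the rest of this section, $\kappa$-patches are enlarged as in Section \ref{sec:ins}, so that their boundaries are far from all the paths considered.

\begin{cor}\label{cor:join}
Let $\eps$ be as in Lemma \ref{lem:thin}. There exists $C_1\ge1$ with the following property. Let $h,\de>0$, and let $J$ be a bounded interval of length at least $2h$. There exists $c=c(\kappa,h,\de,|J|)>0$ such that, for large $n$, if $\g\le\g'$ are sections of a $\kappa$-patch with $\g'-\g\le\eps hn$ on $nJ$, and $z\in\g$, $z'\in\g'$ lie over $nJ$, then, with probability at least $c$, there is a black open path from $D(z,\de n)$ to $D(z',\de n)$ within distance $C_1hn$ of the part of $\g$ over $nJ$.
\end{cor}

\begin{proof}
Form the sandwich with $\lceil4Khn\rceil$ rows on each side. By Lemma \ref{lem:thin}, $X(z_0,\eps hn,hn)$ has probability bounded below, where $z_0\in\g$ lies over the midpoint of $nJ$. In the lower rows, we ask also for a black path that closely follows $\g-\frac12\eps hnu$ over an interval slightly longer than $nJ$, and for a black path joining it to a vertex of $\g$ in $D(z,\de n)$. We ask for the corresponding paths in the upper rows. By Theorem \ref{thm:GM} and the Harris inequality, all these paths exist with probability bounded below. Together they join a vertex of $\g$ near $z$ to a vertex of $\g'$ near $z'$.

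Now sweep the rows away from $\Si$, outermost first, and discard them. The two endpoints are fixed, and Proposition \ref{prop:speed} completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:kappa}}

Suppose the proposition fails. By symmetry between the colours and Lemma \ref{lem:cont}, there are $\kappa$-patches $T_n$ and a compact connected set $\Ga$, not a point, that satisfy \eqref{eq:cont}. Let $\eta>0$.

For large $n$, no section of $T_n$ has one point of $n\Ga$ at least $\eta n$ above it and another at least $\eta n$ below it. To see this, apply Corollary \ref{cor:join} with both $\g$ and $\g'$ equal to such a section. Take $J$ to contain the horizontal projection of $\Ga$ in its interior, $z$ and $z'$ over the ends of $nJ$, and $h,\de$ small. The resulting black path would meet every path sufficiently close to $n\Ga$, contrary to \eqref{eq:cont}.

Use Lemma \ref{lem:order} to pass from the lower boundary of $T_n$ to its upper boundary. Consecutive sections in this sequence differ by at most $2$. Let $\Ga_0\subseteq\Ga$ be compact and non-empty. Let $\g_n$ be the last section having a point of $n\Ga_0$ at least $\eta n$ above it, and $\g_n'$ the first having a point of $n\Ga_0$ at least $\eta n$ below it. By the previous paragraph, $\g_n$ strictly precedes $\g'_n$ for large $n$. Consequently,
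\begin{equation}\label{eq:close}
\text{each point of $n\Ga_0$ is within vertical distance $\eta n+2$ of both $\g_n$ and $\g_n'$.}
\end{equation}

Take first $\Ga_0=\Ga$. Since $\eta$ is arbitrary and sections are $K$-Lipschitz, \eqref{eq:close} shows that $\Ga$ is the graph of a $K$-Lipschitz function on an interval of positive length. Let $J$ be the middle third of this interval.

Now take $\Ga_0$ to be the part of $\Ga$ over $J$, and let $h=|J|/(4C_1)$ and $\eta=\frac13\eps h$. By \eqref{eq:close}, $\g_n'-\g_n\le\eps hn$ on $nJ$ for large $n$. By construction, there are points $z\in\g_n$ and $z'\in\g'_n$ over $nJ$ that lie, respectively, at least $\eta n$ below and above $n\Ga$. Apply Corollary \ref{cor:join} with $\de=\eta/(10K)$. With probability bounded below, a black path goes from below the tube $(n\Ga)^{\de n}$ to above it, while staying within horizontal distance $\frac14|J|n$ of $nJ$. The white path of \eqref{eq:cont} traverses this range within the tube, so the two paths meet. This is a contradiction. \qed

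\section{Proof of Theorem \ref{thm:main}: The general case}\label{sec:gen}

For $n$ in a bounded subset of $[10,\infty)$, the theorem follows from Lemma \ref{lem:fe}, since the absence of a black crossing implies the existence of a white open path of diameter at least $n-3$. If the theorem fails, there are therefore patches $T_n$, covering arbitrarily large discs, and a set $\Ga$ as in Lemma \ref{lem:cont}. We shall surround one point of $n\Ga$ by a black circuit. The following lemma selects the point.

\begin{lemma}\label{lem:light}
Let $z_1,z_2,z_3\in\RR^2$ be distinct. There exist $r\in(0,\frac18)$, $L<\infty$, and a disc $D$ with the following property. For $n$ large and any patch covering $nD$, there exist $i$ and an arc of directions of length $2r$ such that at most $Ln$ tracks with direction in this arc meet $D(nz_i,rn)$.
\end{lemma}

\begin{proof}
Choose seven distinct directions $d_1,\dots,d_7$, none parallel to any $z_i-z_j$. Let $D$ be a disc whose interior contains the $z_i$ and all intersection points of the lines $z_i+\RR d_a$. Let $r$ be small. The rhombi meeting $nD$ have total area at most $Cn^2$. Hence at most $Cn/r$ tracks have area exceeding $rn$ among these rhombi.

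Consider any other track that meets $D(nz_i,rn)$ and has direction within $r$ of $d_a$. Follow it from that disc to the boundary of $nD$. By \eqref{eq:strip}, it stays within $Crn$ of the line $n(z_i+\RR d_a)$. It therefore runs the length of one of the two half-lines of this line from $nz_i$, as far as the boundary of $nD$.

Suppose the conclusion fails with $L=C/r+2M$. For each $i$ and $a$, we may then select a half-line from $z_i$ parallel to $d_a$ that is followed in this way by at least $Mn$ tracks. We claim that two selected half-lines cross at a point interior to both.

For each $a$, two of the three selected half-lines point the same way. Label $a$ by such a pair $\{i,j\}$, and by the side of the line $z_iz_j$ into which they point. There are six labels, so two values of $a$ have the same label. Thus there are non-parallel vectors $d,d'$, pointing into the same side of $z_iz_j$, such that the half-lines along $d$ and $d'$ are selected at both $z_i$ and $z_j$. Write $z_j-z_i=sd-s'd'$. The numbers $s,s'$ are non-zero and have the same sign. If they are positive, $z_i+sd=z_j+s'd'$. If they are negative, $z_i+|s'|d'=z_j+|s|d$. This proves the claim.

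If $r$ was chosen small enough, each track following the first of these half-lines crosses each track following the second, inside $nD$. This gives $M^2n^2$ distinct rhombi, each of area at least some $c>0$ determined by the $d_a$. For large $M$, this exceeds the available area $Cn^2$.
\end{proof}

Apply the lemma to three distinct points of $\Ga$. Along a subsequence, the selected point is always the same; call it $z$. Let $s=rn/10$. Fix an integer $k$ so large that $m=\lceil Ln/k\rceil$ satisfies $\La m\le s/10$ for large $n$.

Divide the arc of Lemma \ref{lem:light} into $k$ equal sub-arcs. For one of these, at most $m$ tracks with direction in the sub-arc meet $D(nz,rn)$. Delete all tracks with direction in this sub-arc. Those that miss the disc are deleted first, leaving the disc unchanged, and then the at most $m$ others. The resulting patch covers $D(nz,rn-m)$. After a rotation, it is a $\kappa$-patch with $\kappa=r/k$, and this value does not depend on $n$.

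Consider the four rectangles obtained by rotating $nz+[-3s,3s]\times[s,2s]$ about $nz$ through multiples of $\frac12\pi$. By Proposition \ref{prop:kappa}, each is crossed in the new patch, in either colour, with probability at least $c>0$. Re-insert the tracks that met the disc, and apply Corollary \ref{cor:stab}. For each rectangle, with $\PP_{T_n}$-probability at least $c-o(1)$ there is a black path within $\frac14s$ of it, whose ends are within $\frac14s$ of its two shorter sides.

By the Harris inequality, all four paths exist with probability bounded below. They contain a black circuit in $D(nz,rn)$ that surrounds $D(nz,\frac12s)$. Since $z\in\Ga$, and $\Ga$ has a point at distance at least $\frac14>r$ from $z$, this contradicts \eqref{eq:cont}. Theorem \ref{thm:main} is proved. \qed

\section{Arm exponents}\label{sec:arms}

\subsection{Anchored arm-events}

Every patch extends to a tiling of the plane, so Theorem \ref{thm:main} holds in patches. Constants in this section depend only on $k$, unless otherwise indicated. As in \cite[Sect.\ 8]{GM}, we tie the inner ends of the arms to vertices that are fixed by the sweeps. The outer ends need no such treatment, because of Proposition \ref{prop:speed}.

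Let $o$ be a vertex of a large patch $T$, and $\g$ a section through $o$ in any direction. Write $A_k(r,R)=A_k(o;r,R)$. An \emph{anchor} is a vertex of $\g\cap D(o,r)$ that is joined to $\partial D(o,R)$ by a monochromatic curve. Let $\wt A_k(r,R)$ be the event that there exist:
\begin{enumerate}
\item[(i)] for $k=1$, a black anchor;
\item[(ii)] for $k=2$, an anchor of each colour;
\item[(iii)] for $k=2j\ge4$, $j$ black anchors, no two of which are joined by a black curve in $D(o,R)$.
\end{enumerate}
By duality, $\wt A_k(r,R)\subseteq A_k(r,R)$.

\begin{prop}\label{prop:sep}
There exist $C,r_1$ such that, for $r\ge r_1$ and $R\ge2r$,
\begin{align}
\PP_T[A_k(r,R)]&\le C\,\PP_T[\wt A_k(\tfrac12r,R)],\label{eq:in}\\
\PP_T[A_k(r,R)]&\le C\,\PP_T[A_k(r,2R)].\label{eq:out}
\end{align}
\end{prop}

This is a form of Kesten's separation theorem \cite{Kes,Nol}. The published versions concern graphs with bounded geometry, so we give a proof in Section \ref{sec:sep}.

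\subsection{Proof of Theorem \ref{thm:arms}}

By Proposition \ref{prop:sep}, multiplying either radius by a bounded factor changes an arm probability by at most a bounded factor. We may thus take the centre to be a vertex $o$, of either colour. By Theorem \ref{thm:main},
\begin{equation}\label{eq:poly}
\PP_T[A_k(r,R)]\ge c\,(r/R)^C,
\end{equation}
so we may also assume that $R/r$ is large. Let $m=\lfloor R/(20\La)\rfloor$.

Let $u$ be parallel to no edge of $T$, and let $\g$ be a $u$-section through $o$. Construct $T'$ by inserting $m$ tracks on each side of $\g$, by $2m$ sweeps from the boundary. The vertices of $\g$ are fixed. Apply Proposition \ref{prop:speed} to this sequence of sweeps and to its time-reversal. Outside an event of probability at most $CR^2e^{-2m}$, the occurrence of $\wt A_k(r,R)$ on $T$ implies that of $\wt A_k(r,\frac12R)$ on $T'$. Indeed, each anchor remains joined to distance $\frac12R$. Moreover, two anchors that are joined within $D(o,\frac12R)$ on $T'$ were joined within $D(o,R)$ on $T$. By \eqref{eq:in}, \eqref{eq:out}, and \eqref{eq:poly},
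\[
\PP_T[A_k(r,R)]\le C\,\PP_{T'}[A_k(r,\tfrac12R)]+CR^2e^{-2m}\le C\,\PP_{T'}[A_k(r,R)].
\]
The same holds with $T$ and $T'$ interchanged.

Start with a large patch $T$ that agrees with $G^\Diamond$ on $D(o,2R)$. Choose $u$ so that neither $u$ nor its perpendicular $u'$ is parallel to an edge of $T$. In $T'$, the segment $o+[-m,m]u$ is a path of edges. Extend it to a $u'$-section, and repeat the construction along this section. In the resulting patch $T''$, the disc $D(o,m)$ is tiled by unit squares. Writing $\asymp$ for equality up to constants, we have
\[
\PP_G[A_k(r,R)]\asymp\PP_{T''}[A_k(r,R)]\asymp\PP_{T''}[A_k(r,m)]=\PP_\square[A_k(r,m)]\asymp\PP_\square[A_k(r,R)].
\]
This proves (a).

For (b), the event $\{v\lra w\}$ implies the independent events $A_1(v;r_0,\frac13R)$ and $A_1(w;r_0,\frac13R)$. This gives the upper bound. For the lower bound, we require in addition that $v$ and $w$ be joined to distance $2r_0$, and that black circuits and crossings link these paths to the two arms, and the arms to each other. These further events have probability bounded below, by Lemma \ref{lem:fe} and Theorem \ref{thm:main}. The Harris inequality and part (a) complete the proof. \qed

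\subsection{Proof of Proposition \ref{prop:sep}}\label{sec:sep}

For $k=1$, both inequalities follow from Theorem \ref{thm:main} and the Harris inequality. Let $k$ be even and $o=0$. We use Kesten's scheme, phrased in terms of interfaces as in \cite{GPS}. By perturbing the radii, we may assume that interfaces are transverse to the circles considered.

\emph{Step 1: Interfaces are usually separated.} Let $\sG_s$ be the following event in the annulus $\{s\le|z|\le\frac32s\}$. For each interface arc $\xi$ crossing the annulus, no interface arc of the annulus that is disjoint from $\xi$ joins the outer circle to a point within $\eta s$ of the inner end of $\xi$. We claim that, for $\eps>0$, there exists $\eta>0$ such that $\PP_T(\sG_s)\ge1-\eps$ for all large $s$, uniformly in $T$.

Let $\mathbb A=\{s\le|z|\le(1+t)s\}$. An interface cannot pass a black radial crossing of $\mathbb A$. By Theorem \ref{thm:main}, we may therefore fix $t$ so small that, with probability at least $1-\frac12\eps$, every interface arc in $\mathbb A$ has diameter less than $\frac14s$. By Theorem \ref{thm:main} and the BK inequality, the mean number of interface arcs crossing $\mathbb A$ is at most some $C(t)$.

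Fix a possible crossing arc $\xi$ of $\mathbb A$, with diameter less than $\frac14s$ and inner end $y$. The event that $\xi$ is an interface arc depends only on the rhombi it visits. The arc cuts $\mathbb A\cap D(y,\frac12s)$ into two sides, one bordering $\xi$ in black and the other in white. Suppose another interface arc of $\mathbb A$ runs from $D(y,\eta s)$ to $\partial D(y,\frac12ts)$, say on the first side. Consider the white curve that runs alongside it. The white core of a rhombus visited by $\xi$ is convex and borders $\xi$ from the second side. The curve can therefore enter such a core only within bounded distance of $y$. Hence there is an open path from $D(y,2\eta s)$ to distance $\frac14ts$ that uses no rhombus visited by $\xi$. This has conditional probability at most $C(\eta/t)^c$. Summing over $\xi$ gives the bound $C(t)(\eta/t)^c$, and the claim follows on taking $\eta$ small.

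\emph{Step 2: Separated arms may be extended.} Let $s_i=2^ir$, and let $I$ be the largest index with $s_I\le R$. We claim that there exists $B$, not depending on $\eta$, such that
\begin{equation}\label{eq:ext}
\PP_T[A_k(s_i,R)\cap\sG_{s_i}]\le C(\eta)B^i\,\PP_T[\wt A_k(\tfrac12r,R)],\qquad 0\le i<I.
\end{equation}

Write $s=s_i$. On the event on the left, at least $k$ interface arcs cross from radius $R$ to radius $s$. Take $k$ consecutive ones, and the monochromatic curves running along their anticlockwise sides. These arms alternate in colour, and each stays at distance at least $\frac34\eta s$ from the inner ends of the others. Fix a net of mesh $\eta s/40$ on $\partial D(0,s)$. At the cost of a factor $C(\eta)$, we may specify the colours of the arms, and points $y_1,\dots,y_k$ of the net, and consider the following event $E$: for each $j$, there is an arm of the $j$th colour that ends in $D(y_j,\eta s/40)$ and avoids $D(y_l,\frac12\eta s)$ for $l\ne j$.

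Choose disjoint corridors that lead inwards from the discs $D(y_j,\eta s/10)$, and finally wind twice around $0$ in the annulus with radii $\frac14r$ and $\frac12r$. Link the white corridors to one another inside $D(0,\frac14r)$. Apart from these links, the corridors are to be more than $4$ apart, and more than $4$ from $\partial D(0,s)$ outside their discs. Inside radius $\frac34s$, their widths may be taken proportional to the distance from $0$, with a ratio depending only on $k$.

Let $F$ be the event that, for each $j$, a circuit of the $j$th colour in $D(y_j,\eta s/10)$ surrounds $D(y_j,\eta s/40)$ and is continued by an open path along the $j$th corridor, and that the white paths are joined through the links. By Theorem \ref{thm:main}, $\PP_T(F)\ge c(\eta)B^{-i}$ for large $r$.

Condition on the rhombi that meet none of the discs, corridors, and links. Both $E$ and $F$ are then increasing, provided we order the two states of each remaining rhombus according to the colour of its region. By the Harris inequality, $\PP_T(E\cap F)\ge\PP_T(E)\PP_T(F)$.

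On $E\cap F$, each extended arm winds twice around $0$, and so meets the section $\g$ at a vertex. When $k\ge4$, the linked white arms separate the black arms from one another in $D(0,R)$. Thus $\wt A_k(\frac12r,R)$ occurs, and \eqref{eq:ext} is proved. The same corridors, started outside $D(0,R)$, show that $\PP_T[\wt A_k(\frac12r,R)]\ge cB^{-I}$.

\emph{Step 3: Summation.} Decompose according to the first $i<I$ for which $\sG_{s_i}$ occurs. By independence on disjoint annuli and Steps 1 and 2,
\[
\PP_T[A_k(r,R)]\le\eps^I+\sum_{i<I}\eps^i\,\PP_T[A_k(s_i,R)\cap\sG_{s_i}]
\le C(\eta)\sum_{i\le I}(\eps B)^i\,\PP_T[\wt A_k(\tfrac12r,R)].
\]
Take $\eps=1/(2B)$ to obtain \eqref{eq:in}.

For \eqref{eq:out}, interchange the roles of the inner and outer circles. Step 1 is applied to the outer ends of interfaces in $\{\frac23s\le|z|\le s\}$, the scales are $s_i=2^{-i}R$, and the corridors lead outwards to $\partial D(0,2R)$, with no winding or linking. \qed

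\end{document}
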